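# Regular semigroup algebras that are not locally finite, and the Kurosh problem for simple algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite six-generated monoid whose algebra is von Neumann regular over every field of positive characteristic. This answers Okniński's finiteness problem for regular semigroup algebras in the negative. The same construction gives, over every field, a two-generated infinite-dimensional algebra that is simple, algebraic and von Neumann regular.

## 1. Introduction

An element $a$ of a ring is *regular* if it has a *quasi-inverse*, meaning an element $b$ with $aba=a$. A ring is (von Neumann) *regular* if all its elements are regular.

### Regular semigroup algebras

Let $K$ be a field and $S$ a semigroup. If $K[S]$ is regular, must $S$ be locally finite? The following was known.

- The answer is yes for groups (see Connell [C]). Weissglass [W] began the study of the semigroup case in 1970.
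- Okniński proved that $S$ must be periodic, and characterized regularity when $S$ has the descending chain condition on principal ideals [O1]. He obtained a positive answer in characteristic zero (see [O3]). In [O2] he reduced the question for finitely generated $S$ to the case of finite principal factors.
- Steinberg and van Wyk [SW] obtained a positive answer for inverse semigroups in every characteristic.

We settle the remaining case, that of arbitrary semigroups in positive characteristic.

**Theorem A.** *There is an infinite monoid $S$, generated by six elements, such that $K[S]$ is regular and algebraic over $K$ for every field $K$ of positive characteristic.*

Consequently, the implication "$K[S]$ regular $\Rightarrow$ $S$ locally finite" holds for a field $K$ if and only if $\operatorname{char}K=0$.

### The Kurosh problem for simple algebras

Golod [G] constructed finitely generated infinite-dimensional algebraic algebras. Bell and Small [BS] constructed *primitive* examples over every field, answering a question of Kaplansky. Two-generated primitive examples appear in [BSS]. Smoktunowicz [Sm] constructed simple nil algebras over countable fields, but a simple nil algebra is never finitely generated.

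The recent preprint [OA] constructs a finitely generated infinite-dimensional algebraic *division* algebra. Its ground field is countable, has characteristic zero, and is produced by the construction. We obtain simple examples over any prescribed field.

**Theorem B.** *Over every field $K$ there is a two-generated infinite-dimensional unital algebra that is simple, regular and algebraic over $K$.*

To my knowledge, no finitely generated infinite-dimensional simple algebraic algebra was known in positive characteristic or over an uncountable field. In Theorem B, "simple" cannot be strengthened to "division", since algebraic division algebras over finite or algebraically closed fields are commutative.

### Method

In the argument of [SW], regularity supplies a finitely supported element whose coefficients sum to $1$ over each fibre of the range map. Because these fibre sums do not vanish, finite support bounds the fibres of finitely generated subgroupoids. Section 2 shows how much of this argument survives in an arbitrary semigroup.

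Fibre sums also appear in our construction. As in the sufficiency proof of [SW], our algebras are direct limits of algebras built from matrix layers. Lemma 4.1 shows that the only obstruction to regularity passed from one layer to the next consists of fibre sums of the coefficients of a quasi-inverse. In positive characteristic, we can choose the fibres so that all these sums vanish.

We also use Rees matrix semigroups and Higman's linearization trick. Imposing countably many conditions in turn while retaining free variables is a familiar scheme for Kurosh-type problems; compare [G, OA].

### Standard facts

Regularity passes to quotients, matrix rings and ideal extensions. A finitely generated left ideal of a regular ring is generated by an idempotent. See [Go, Chapter 1] for these facts. We also use the following two, where $A$ is a unital $K$-algebra.

**(F1)** *If $K'\supseteq K$ is a field and $a\in A$ is regular in $K'\otimes_KA$, then $a$ is regular in $A$.*

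To see this, apply a $K$-linear retraction $K'\to K$ to the equation $aba=a$.

**(F2)** *If $K(t)\otimes_KA$ is regular, then $A$ is algebraic.*

For $a\in A$, the element $t-a$ is not a zero divisor, so regularity makes it invertible. Hence $(t-a)\sum_i b_it^i=h(t)$ for some $b_i\in A$ and some nonzero $h\in K[t]$. With $b_{-1}=0$, we get $h(a)=\sum_i a^i(b_{i-1}-ab_i)=0$.

## 2. What finite support forces

This section is not needed for the construction, but it shows what a counterexample must avoid. Part (a) below is Okniński's argument. Part (b) extends the local finiteness theorem of [SW] by their method.

**Proposition 2.1.** *Let $S$ be a semigroup and $K$ a field such that $K[S]$ is regular.*

*(a) If $\operatorname{char}K=0$, then $S$ is locally finite.*

*(b) In any characteristic, every inverse subsemigroup of $S$ is locally finite.*

*Proof.* Adjoining an identity preserves regularity of the algebra, so assume that $S$ is a monoid.

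(a) By (F1), $\mathbb Q[S]$ is regular. For $s_1,\dots,s_m\in S$, put $z=\frac1{2m}\sum s_i$. Then $1-z$ is invertible in $\ell^1(S)$, so its quasi-inverse in $\mathbb Q[S]$ equals $\sum_{k\geq 0} z^k$. The support of this series is the submonoid generated by the $s_i$, which is therefore finite.

(b) Let $U$ be an inverse subsemigroup generated by a finite set $X$ closed under inversion $x\mapsto x^*$. Let $L$ be the left ideal of $K[S]$ generated by the elements $x-xx^*$, $x\in X$. As in [SW], for $t=sx$ with $s\in U$ and $x\in X$ we have
$$t-tt^*=s(x-xx^*)-sxx^*(s^*-s^*s).$$
By induction on word length, $t-tt^*\in L$ for all $t\in U$.

Let $e=\sum_x c_x(x-xx^*)$ be an idempotent generator of $L$, and put $k=\sum_x|\operatorname{supp}c_x|$. Then $t-tt^*=(t-tt^*)e$ is a linear combination of at most $2k$ differences $sx-sxx^*$ with $s\in S$ and $x\in X$. Regard these differences as edges of a graph on $S$. Summing coefficients over the connected component of $t$ shows that $tt^*$ lies in that component.

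An edge is crossed, in either direction, by right multiplication by an element of $X$. Thus $t=tt^*w$ for a word $w$ of length at most $2k$. The $\mathscr R$-classes of $U$, and by inversion its $\mathscr L$-classes, therefore have uniformly bounded size. An inverse semigroup with this property is locally finite [SW, Appendix]. ∎

## 3. Substitutions

Let $\Lambda$ be $\mathbb Z$ or $\mathbb Q$. We use $\mathbb Z$ for positive characteristic and $\mathbb Q$ for characteristic zero. For an alphabet $X$, write $X^*$ for the free monoid and $\Lambda\langle X\rangle$ for the free algebra. From now on, rings and homomorphisms are unital, and **every alphabet is finite with at least six letters**.

Given $X$, put $n=\lfloor |X|/2\rfloor-1\ge2$, and name $2n+2$ distinct letters of $X$ as
$$x_1,\dots,x_n,\quad x_1',\dots,x_n',\quad f,\quad g.$$
Let $T=\{0,1\}\cup\{e_{ij}:0\le i,j\le n\}$ be the monoid of matrix units with an identity adjoined, and put $T^\#=T\setminus\{0\}$. Let $B$ be its contracted algebra over $\Lambda$: it has basis $T^\#$, and the zero of $T$ is the zero of $B$. Then
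$$B\cong\Lambda\times M_{n+1}(\Lambda),\qquad 1\mapsto(1,I),\quad e_{ij}\mapsto(0,E_{ij}).\tag{1}$$

Define a linear map $\delta:B\to\Lambda$ by $\delta(1)=1$, $\delta(e_{ij})=1$ if $j\equiv i+1\pmod{n+1}$, and $\delta(e_{ij})=0$ otherwise. In the basis consisting of $1-\sum e_{ii}$ and the $e_{ij}$, the Gram matrix of the form $(b,b')\mapsto\delta(bb')$ is a permutation matrix. So $B$ has a basis $\{t^\vee:t\in T^\#\}$ such that, for $s,t\in T^\#$, $\delta(st^\vee)$ is $1$ if $s=t$ and $0$ otherwise.

Let $\pi$ be the representation of $B$ on $B\oplus B$ by left multiplication. Put
$$u_1=(1,0),\qquad u_2=(0,1),\qquad v_i(b_1,b_2)=\delta(b_i)\quad(i=1,2).$$
Use the basis $\{\pi(s)u_i:s\in T^\#,\ i=1,2\}$ to identify $B\oplus B$ with the module of columns $\Lambda^\nu$, where $\nu=2|T^\#|$. The functionals $v_j\pi(t)$, for $t\in T^\#$ and $j=1,2$, are then the rows of a matrix $P\in GL_\nu(\Lambda)$.

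**Definition.** A *labelling* by an alphabet $Y$ is a map $\ell:T\to\bigoplus_{y\in Y}\Lambda y$ with $\ell(0)=\ell(1)=0$ whose values span $\bigoplus_y\Lambda y$. When $\Lambda=\mathbb Z$, we also require every value to be a letter or $0$.

For $t\in T^\#$, define $N_t\in M_\nu(\Lambda)$ by $N_t(b_1,b_2)=(b_2t^\vee,0)$. Given a labelling, put
$$N=\sum_{t\in T^\#}\ell(t)N_t\in M_\nu(\Lambda\langle Y\rangle),\qquad w_i=(I+N)u_i .$$
The definitions give, for all $t\in T$,
$$N^2=0,\quad N\pi(t)=\pi(t)N,\quad Nu_1=0,\quad v_2N=0,\quad v_1\pi(t)Nu_2=\ell(t).\tag{2}$$
It follows that
$$\big(v_i\pi(t)w_j\big)_{i,j}=\begin{pmatrix}\delta(t)&\ell(t)\\0&\delta(t)\end{pmatrix}.\tag{3}$$

The *substitution* from $X$ to $Y$ determined by $\ell$ is the homomorphism
$$\Phi=(\tau,\varphi):\Lambda\langle X\rangle\longrightarrow B\times M_\nu(\Lambda\langle Y\rangle)$$
defined by
$$x_i\mapsto(e_{i0},\pi(e_{i0})),\quad x_i'\mapsto(e_{0i},\pi(e_{0i})),\quad f\mapsto(0,w_1v_2),\quad g\mapsto(0,w_2v_1).$$
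If $|X|$ is odd, the remaining letter is sent to $0$.

Call a homomorphism $\theta:\mathbb Z\langle Y\rangle\to R$ a *monoid quotient* if the set $\theta(Y^*)\setminus\{0\}$ is a $\mathbb Z$-basis of $R$.

**Lemma 3.1.** *The map $\Phi$ is surjective. If $\Lambda=\mathbb Z$ and $\theta:\mathbb Z\langle Y\rangle\to R$ is a monoid quotient, then so is*
$$(\mathrm{id}\times M_\nu(\theta))\circ\Phi:\mathbb Z\langle X\rangle\to B\times M_\nu(R).$$

*Proof.* Let $W$ be the multiplicative monoid generated by $\ell(T)$. It contains $0$ and spans $\Lambda\langle Y\rangle$. When $\Lambda=\mathbb Z$, it equals $Y^*\cup\{0\}$. We claim that $\Phi(X^*)$ consists exactly of the elements
$$(t,\pi(t))\quad\text{and}\quad(0,\ \pi(s)w_i\,\omega\,v_j\pi(t))\qquad(s,t\in T;\ i,j\in\{1,2\};\ \omega\in W).\tag{4}$$

By (3), these elements form a monoid, and this monoid contains $\Phi(X)$. Conversely, words in the $x_i$ and $x_i'$ give every $(t,\pi(t))$. Since $\varphi(fg)=w_1v_1$ and $\varphi(gf)=w_2v_2$, we obtain all four elements $(0,w_iv_j)$. The identity
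$$(w_i\omega v_1)\,\pi(t)\,(w_2v_j)=w_i\,\omega\ell(t)\,v_j$$
then gives every $(0,w_i\omega v_j)$ by induction. The claim follows.

For $s,t\in T^\#$ we have
$$\pi(s)w_i\,\omega\,v_j\pi(t)=(I+N)\,\big(\omega E_{(s,i),(t,j)}\big)\,P,$$
and both $I+N$ and $P$ are invertible. So the second family in (4) spans $0\times M_\nu(\Lambda\langle Y\rangle)$. The nonzero members of the first family project bijectively onto a basis of $B$. Hence $\Phi$ is surjective.

After we apply $\theta$, the nonzero members of the second family are the elements
$$\big(0,\ \theta(I+N)\,(zE_{(s,i),(t,j)})\,P\big),\qquad z\in\theta(Y^*)\setminus\{0\}.$$
These form a $\mathbb Z$-basis of $0\times M_\nu(R)$, which proves the second assertion. ∎

## 4. The effect of a substitution on a matrix

Let $K$ be a field that is a $\Lambda$-algebra. We extend scalars to $K$, and apply $\tau$, $\pi$ and $\varphi$ to matrices entrywise.

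For square matrices over a ring, write $a\sim a'$ if they differ by invertible left and right factors after each is enlarged by a diagonal identity block of a suitable size. This equivalence relation preserves regularity. It is also preserved by applying a homomorphism such as $\varphi$ entrywise. Block elimination gives
$$a+UV\ \sim\ \begin{pmatrix}a&U\\V&-I\end{pmatrix}.\tag{5}$$

A *pencil of width $d$* over $X$ is a matrix presented in the form
$$a=c+\beta\Big(\sum_{x\in X}\rho_x\,x\Big)\gamma,\tag{6}$$
where $c\in M_m(K)$, $\beta\in K^{m\times d}$, $\gamma\in K^{d\times m}$ and $\rho_x\in M_d(K)$. The size $m$ is arbitrary. We call the $\rho_x$ its *coefficients*. Using (5) repeatedly to split monomials shows that every square matrix over $K\langle X\rangle$ is equivalent to a pencil of some width. This is Higman's trick.

By (1), the algebra $M_m(K\otimes B)$ is semisimple, so $\tau(a)$ has a quasi-inverse. Note that $\tau(a)$ does not depend on the labelling.

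**Lemma 4.1.** *Let $a$ be the pencil (6). Let $b=\sum_{t\in T^\#}b_t\,t$, with $b_t\in M_m(K)$, be a quasi-inverse of $\tau(a)$. There are matrices $c',\beta',\gamma'$ over $K$ such that, for every labelling $\ell$,*
$$\varphi(a)\ \sim\ c'+\beta'\Big(\sum_{t\in T^\#}(\gamma b_t\beta)\,\ell(t)\Big)\gamma' .$$
*In particular, $\varphi(a)$ is equivalent to a pencil of the same width $d$.*

When every label is a letter or $0$, the new coefficient of $y$ is the fibre sum $\sum_{\ell(t)=y}\gamma b_t\beta$.

*Proof.* Put $\mathbf a=\pi(\tau(a))$, $\mathbf b=\sum_t b_t\otimes\pi(t)$, $\mathbf N=I_m\otimes N$, and
$$U=\begin{pmatrix}\beta\rho_f\otimes u_1&\ \beta\rho_g\otimes u_2\end{pmatrix},\qquad V=\begin{pmatrix}\gamma\otimes v_2\\ \gamma\otimes v_1\end{pmatrix}.$$
The matrices $\mathbf a,\mathbf b,U,V$ have entries in $K$, and $\mathbf{aba}=\mathbf a$. By (2), $\mathbf N$ commutes with $\mathbf a$ and $\mathbf b$, and $\mathbf N^2=0$. The definition of $\varphi$ and (5) give
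$$\varphi(a)=\mathbf a+(I+\mathbf N)UV\ \sim\ \begin{pmatrix}\mathbf a&(I+\mathbf N)U\\V&-I\end{pmatrix}.$$

The matrix $\mathbf N(I-\mathbf{ab})$ has square zero, so $I-\mathbf N(I-\mathbf{ab})$ is invertible. Multiplying the first block row on the left by it turns that row into
$$\begin{pmatrix}\mathbf a&\ U+\mathbf{abN}U\end{pmatrix}.$$
Now multiply the first block column on the right by $\mathbf{bN}U$ and subtract the result from the second block column. We obtain
$$\varphi(a)\ \sim\ \begin{pmatrix}\mathbf a&U\\V&-I-V\mathbf{bN}U\end{pmatrix}.$$
The only term that is not constant is $V\mathbf{bN}U$. By (2), it equals
$$\begin{pmatrix}0&0\\0&\ \sum_t(\gamma b_t\beta)\rho_g\,\ell(t)\end{pmatrix}.$$
Absorbing the sign into $\beta'$ and the factor $\rho_g$ into $\gamma'$ gives the stated form. ∎

Next we choose a quasi-inverse whose coefficients mostly have a product form.

**Lemma 4.2.** *Let $a$ be the pencil (6). There are a set $J\subseteq\{1,\dots,n\}$ with $|J|\ge n-2d^2$, a matrix $G\in M_d(K)$, and matrices $c',\beta',\gamma'$ over $K$ with the following property. For every labelling $\ell$ that vanishes outside $\{e_{ij}:i,j\in J,\ i\ne j\}$,*
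$$\varphi(a)\ \sim\ c'+\beta'\Big(\sum_{i,j\in J,\ i\ne j}\rho_{x_i}G\rho_{x_j'}\ \ell(e_{ij})\Big)\gamma' .$$

*Proof.* Multiplying $a$ on both sides by invertible constant matrices changes $c,\beta,\gamma$ but not the coefficients. So we may assume $c^2=c$.

Put $\alpha_i=\beta\rho_{x_i}\gamma$ and $\alpha_i'=\beta\rho_{x_i'}\gamma$. Under (1), $\tau(a)$ corresponds to $(c,M)$, where
$$M=\begin{pmatrix}c&\alpha_1'&\cdots&\alpha_n'\\ \alpha_1&c&&\\ \vdots&&\ddots&\\ \alpha_n&&&c\end{pmatrix}$$
and the blocks are indexed by $0,\dots,n$. Define the invertible matrices
$$L=I-\sum_{j=1}^n\alpha_j'c\otimes E_{0j},\qquad L'=I-\sum_{i=1}^n c\alpha_i\otimes E_{i0}.$$
Then $LML'=C+Z$, where $C=\operatorname{diag}(0,c,\dots,c)$ and the only possibly nonzero blocks of $Z$ are
$$Z_{00}=c-\sum_i\alpha_i'c\alpha_i,\qquad Z_{i0}=(I-c)\alpha_i,\qquad Z_{0j}=\alpha_j'(I-c)\qquad(i,j\ge1).$$
In particular, $C^2=C$ and $CZ=ZC=0$.

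Choose $J_0\subseteq\{1,\dots,n\}$ with $|J_0|\le2d^2$ such that the $\rho_{x_i}$ with $i\in J_0$ span all the $\rho_{x_i}$ over $K$, and likewise for the $\rho_{x_i'}$. Put $J=\{1,\dots,n\}\setminus J_0$. Let $E$ be the coordinate projection onto the blocks indexed by $\{0\}\cup J_0$.

The rows of $EZ$ span the row space of $Z$, and the columns of $ZE$ span its column space. Hence $Z=P_1EZ=ZEP_2$ for some matrices $P_1,P_2$ over $K$. Take any quasi-inverse $Z'$ of $Z$, and put
$$H=(I-C)\,EP_2Z'P_1E\,(I-C).$$
Then $ZHZ=Z$ and $CH=HC=0$. Also $H=EHE$, because $E$ commutes with $C$.

It follows that $C+H$ is a quasi-inverse of $C+Z$. Thus $b=(c,\ L'(C+H)L)$ is a quasi-inverse of $\tau(a)$.

Let $i,j\in J$ be distinct. By (1), the coefficient $b_{e_{ij}}$ is the $(i,j)$ block of $L'(C+H)L$. The $(i,j)$, $(i,0)$ and $(0,j)$ blocks of $C+H$ vanish, so $b_{e_{ij}}=c\alpha_iH_{00}\alpha_j'c$. With $G=\gamma H_{00}\beta$, this gives
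$$\gamma b_{e_{ij}}\beta=(\gamma c\beta)\ \rho_{x_i}G\rho_{x_j'}\ (\gamma c\beta).$$
Apply Lemma 4.1 and absorb the two outer factors into $\beta'$ and $\gamma'$. ∎

## 5. Making one matrix regular

Call a field $K$ *admissible* if either $\Lambda=\mathbb Z$ and $\operatorname{char}K>0$, or $\Lambda=\mathbb Q$ and $\operatorname{char}K=0$.

**Proposition 5.1.** *Let $K$ be admissible, and let $a$ be a square matrix over $K\langle X\rangle$. There is a nonempty finite sequence of substitutions over $\Lambda$, starting from $X$, such that applying their maps $\varphi$ in turn sends $a$ to a regular matrix.*

*Proof.* We may assume that $a$ is a pencil of some width $d\geq1$. After each substitution we replace the matrix by the equivalent pencil given by Lemma 4.1 or 4.2. The width therefore remains $d$ throughout.

**Step 1: enlarge the alphabet.** Choose $r_*\ge6$ such that, for every $r\ge r_*$, the number $h=\lfloor r/2\rfloor-1-2d^2$ is positive and satisfies $h(h-1)\ge r^{3/2}$.

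Labelling all the $e_{ij}$ by distinct letters takes an alphabet of size $r\ge6$ to one of size $\lfloor r/2\rfloor^2>r$. By Lemma 4.1, finitely many such substitutions give a pencil of width $d$ on $r_0\ge r_*$ letters.

**Step 2: make the alphabet outgrow the span of the coefficients.** Apply Lemma 4.2 repeatedly. Each time, label the $e_{ij}$ with $i,j\in J$ and $i\ne j$ by distinct letters, and label all other elements by $0$. Let $r_k$ be the number of letters after $k$ applications, and let $G_k$ be the matrix $G$ used in the $k$th application. By the choice of $r_*$,
$$r_k\ge r_0^{(3/2)^k}.$$

By induction, each coefficient after $k$ applications is a product of $2^{k+1}-1$ matrices, each of which is one of the $r_0$ initial coefficients or one of $G_1,\dots,G_k$. These $r_0+k$ matrices have $d^2(r_0+k)$ entries in total. Every entry of a coefficient is an integer polynomial of degree less than $2^{k+1}$ in these commuting elements of $K$. So the span of the coefficients **over the prime field** of $K$ has dimension at most
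$$\Delta_k=d^2\,2^{(k+1)d^2(r_0+k)}.$$
Since $\log\Delta_k=O(k^2)$, we have $r_k/\Delta_k\to\infty$.

**Step 3: cancel.** Let $p=\operatorname{char}K$ if this is positive, and let $p=2$ otherwise. Fix $k\ge1$ with $r_k\ge6p\Delta_k$. Let $\mathcal Z$ be the set of the $r_k$ matrix units labelled by letters in the $k$th application. For $z=e_{ij}\in\mathcal Z$, let $\sigma_z=\rho_{x_i}G_k\rho_{x_j'}$ be the corresponding coefficient.

Partition $\mathcal Z$ into six sets $\mathcal Z_1,\dots,\mathcal Z_6$, each of size at least $p\Delta_k$. We claim that for each $s$ there is a relation
$$\sum_{z\in\mathcal Z_s}\lambda_z\sigma_z=0\tag{7}$$
with $\lambda_z\in\Lambda$ not all zero, and with all $\lambda_z\in\{0,1\}$ if $\Lambda=\mathbb Z$.

For $\Lambda=\mathbb Q$, this is linear dependence. For $\Lambda=\mathbb Z$, consider the equation $\sum_{z\in\mathcal Z_s}\xi_z^{\,p-1}\sigma_z=0$ in unknowns $\xi_z\in\mathbb F_p$. It amounts to at most $\Delta_k$ homogeneous equations of degree $p-1$ in more than $(p-1)\Delta_k$ unknowns. By the Chevalley–Warning theorem it has a nonzero solution. Take $\lambda_z=1$ when $\xi_z\neq0$, and $\lambda_z=0$ otherwise. This proves the claim.

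Keep all the earlier substitutions, but replace the labelling in the $k$th application by
$$\ell(z)=\lambda_z\,y_s\quad(z\in\mathcal Z_s),\qquad \ell(t)=0\quad(t\notin\mathcal Z).$$
This is a labelling by $\{y_1,\dots,y_6\}$, because each relation (7) is nontrivial. The set $J$ and the matrix $G_k$ in Lemma 4.2 do not depend on the labelling. By that lemma and (7), the resulting matrix is equivalent to a matrix $c'$ with entries in $K$. It is therefore regular. ∎

## 6. Proofs of the theorems

### The limit algebra

Start with an alphabet $X_0$ of six letters. Consider a sequence of substitutions
$$\Phi_k=(\tau_k,\varphi_k):\Lambda\langle X_k\rangle\to B_k\times M_{\nu_k}(\Lambda\langle X_{k+1}\rangle),\qquad k\ge0.$$
Put $\mu_0=1$ and $\mu_k=\nu_0\cdots\nu_{k-1}$, and define
$$F_k=\prod_{j<k}M_{\mu_j}(B_j),\qquad A_k=F_k\times M_{\mu_k}(\Lambda\langle X_k\rangle).$$
Thus $A_0=\Lambda\langle X_0\rangle$. Define $A_k\to A_{k+1}$ to be the identity on $F_k$ and $\Phi_k$, applied entrywise, on the last factor. These maps are surjective by Lemma 3.1. So $A=\varinjlim A_k$ is a quotient of $\Lambda\langle X_0\rangle$.

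**Proposition 6.1.** *The substitutions can be chosen so that $K\otimes_\Lambda A$ is regular for every admissible field $K$.*

*Proof.* For each admissible characteristic $p$, let $\Omega_p$ be an algebraically closed field of countably infinite transcendence degree over the prime field of characteristic $p$. There are countably many pairs $(p,a)$ with $a\in\Omega_p\langle X_0\rangle$. Enumerate them and treat them in turn.

Suppose that the sequence has been built as far as $A_k$, and that $(p,a)$ is the next pair. The last component of the image of $a$ in $\Omega_p\otimes A_k$ is a square matrix over $\Omega_p\langle X_k\rangle$. By Proposition 5.1, we can extend the sequence to a stage $k'>k$ at which the last component of the image of $a$ is regular. The other component lies in $\Omega_p\otimes F_{k'}$, which is semisimple by (1). So the image of $a$ is regular in $\Omega_p\otimes A_{k'}$, and it remains regular at all later stages.

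This process defines an infinite sequence for which every $\Omega_p\otimes A$ is regular.

Now let $K$ be admissible of characteristic $p$. Any element of $K\otimes A$ lies in $K'\otimes A$ for some finitely generated subfield $K'\subseteq K$. The field $K'$ embeds in $\Omega_p$, so $K'\otimes A$ is regular by (F1). Hence $K\otimes A$ is regular. ∎

For each choice of $\Lambda$, fix such a sequence.

### Proof of Theorem A

Take $\Lambda=\mathbb Z$, and let $S$ be the image of $X_0^*$ in $A$. This is a six-generated monoid. It contains $0$, which is the image of $x_1^2$.

We have
$$A_k=B_0\times M_{\nu_0}\big(B_1\times M_{\nu_1}(\cdots)\big).$$
Applying Lemma 3.1 $k$ times, starting from the identity map of $\mathbb Z\langle X_k\rangle$, shows that $A_0\to A_k$ is a monoid quotient.

Consider a linear relation among distinct nonzero elements of $S$, and represent these elements by words. The relation already holds in some $A_k$. The images of the words in $A_k$ are distinct and nonzero, so the relation is trivial. Thus $S\setminus\{0\}$ is a $\mathbb Z$-basis of $A$.

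The ring $A$ maps onto every $F_k$, and the $\mathbb Z$-ranks of the $F_k$ are unbounded. Hence $S$ is infinite.

Let $K$ be a field of positive characteristic. The zero element of $S$ is a central idempotent of $K[S]$ that spans a one-dimensional ideal, and the quotient by this ideal is $K\otimes A$. Therefore
$$K[S]\cong K\times(K\otimes A),$$
which is regular by Proposition 6.1. The same argument shows that $K(t)[S]$ is regular, so $K[S]$ is algebraic by (F2). ∎

### Proof of Theorem B

Choose $\Lambda$ so that $K$ is admissible. The direct limit of the algebras $M_{\mu_k}(K\langle X_k\rangle)$ along the maps $\varphi_k$ is a quotient of $K\otimes A$. It is nonzero because these maps are unital. Let $Q$ be its quotient by a maximal two-sided ideal.

Then $Q$ is simple and regular, and it is generated by six elements $q_1,\dots,q_6$. For every $k$ there is a unital, hence injective, $K$-algebra homomorphism $M_{\mu_k}(K)\to Q$. Since $\mu_k\to\infty$, the algebra $Q$ is infinite-dimensional. Moreover, $K(t)\otimes_KQ$ is a quotient of $K(t)\otimes_\Lambda A$, so it is regular.

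It follows that $M_7(Q)$ is simple, regular and infinite-dimensional. It is algebraic by (F2), because $M_7(K(t)\otimes_K Q)$ is regular. We finish with the standard check that it is generated by
$$u=\sum_{i=1}^{6}E_{i,i+1},\qquad v=E_{71}+\sum_{i=1}^6q_iE_{7,i+1}.$$

The subalgebra generated by $u$ and $v$ contains $vu^6=E_{77}$, and hence $u^{7-i}E_{77}=E_{i7}$ for all $i$. It then contains $vE_{i+1,7}=q_iE_{77}$ for $1\le i\le 6$, and so it contains $QE_{77}$. Since
$$vu^{j-1}=E_{7j}+\sum_{l>j}q_{l-j}E_{7l},$$
descending induction on $j$ shows that it contains every $E_{7j}$. It therefore contains every $E_{i7}(QE_{77})E_{7j}=QE_{ij}$, and equals $M_7(Q)$. ∎
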